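\documentclass[12pt,onecolumn,journal]{IEEEtran}
\usepackage{amsmath,amssymb}

\newcommand{\Hm}{{\bf H}}
\newcommand{\Fc}{{\cal F}}
\newcommand{\Pc}{{\cal P}}
\newcommand{\Qc}{{\cal Q}}
\newcommand{\Tc}{{\cal T}}
\newcommand{\Uc}{{\cal U}}
\newcommand{\Vc}{{\cal V}}
\newcommand{\Xc}{{\cal X}}
\newcommand{\Yc}{{\cal Y}}
\newcommand{\Zc}{{\cal Z}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\title{Interference Alignment for Secret Sharing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper considers the problem of sharing a single secret bit among
$n$ parties according to an arbitrary monotone access structure. It is
shown that shares of
$\left(\frac{1+2\sqrt2}{3}\right)^{n+o(n)}=O(1.277^n)=O(2^{0.353n})$
bits always suffice, with perfect correctness, perfect secrecy, and
{\em no amortization} over long secrets. The best published bound is
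$2^{0.496n+o(n)}$, and linear schemes over a fixed field need
$2^{n/2-o(n)}$. The saving comes from letting exponentially many
coalitions reuse one short key. Reuse creates interference, which the
scheme {\em aligns} at every unauthorized coalition so that a few
noise bits absorb it, while every authorized coalition is able to
cancel it. The construction is elementary, and its only non-linear
step is a rounding operation.
\end{abstract}

\section{Introduction}

Secret sharing was introduced for threshold structures by
Shamir~\cite{Shamir} and Blakley~\cite{Blakley}. A dealer hands a
share to each of $n$ parties, so that authorized coalitions recover a
secret and all other coalitions learn nothing about it. The notion was
then extended to arbitrary monotone access
structures~\cite{Ito,Benaloh}. However, those general constructions
have shares of $2^{n-o(n)}$ bits in the worst case, whereas the
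classical lower bound is $\Omega(n/\log n)$~\cite{Csirmaz}, recently
raised to $\Omega(n)$~\cite{Williamson}. Narrowing this gap is a
central open problem of information theoretic cryptography.

The upper bound has moved considerably in recent years. Liu and
Vaikuntanathan~\cite{LV} obtained shares of $2^{0.994n}$ bits, building
on protocols for conditional disclosure of secrets~\cite{LVW1,LVW2}.
The exponent was reduced to $0.892$ in~\cite{ABFNP}, to $0.637$
in~\cite{ABNP}, and to $0.585$ in~\cite{AN}. The work closest to the
present one is that of Nir~\cite{Nir}, who gave a linear scheme with
shares of $2^{\lceil n/2\rceil-1}+1$ bits. This matches the counting
lower bound of $2^{n/2-o(n)}$ for linear schemes over a fixed field. By
combining a variant of it with a non-linear scheme of~\cite{ABNP}, he
also reached $2^{0.496n+o(n)}$. These results leave open whether
non-linear schemes can go substantially below the linear barrier.

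Here, this question is answered in the affirmative by achieving the
exponent
\begin{equation}\label{eq:c}
c\triangleq\log_2\frac{1+2\sqrt2}{3}=0.3517\ldots
\end{equation}
for one-bit secrets. Our scheme has an analogue in the work of Koyluoglu, El
Gamal, Lai, and Poor~\cite{KELP}, who applied interference
alignment~\cite{CJ} to wireless secrecy. In their scheme, the signals
reaching an eavesdropper are packed into a small subspace, so that a
limited amount of randomization hides all of them, while the intended
receiver can still separate its own signal. A similar effect occurs here,
with coalitions in the role of receivers. No result about Gaussian
channels is used.

The argument has two parts. In the first, we build a scheme in which
one key serves many coalitions. A change in that key disturbs many
terms of the shares, and these unwanted changes are the interference.
Two properties make it harmless: 1) at an unauthorized coalition, the
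interference takes {\em the same value} on all the observations that
are protected by a common noise bit, and 2) at an authorized coalition,
each interfering term either cancels or can be computed. The resulting
share size is essentially the {\bf sum} of the number of key labels and
the number of check labels, where a separate scheme for every pair of
labels would cost their product. In the second part, we construct such
labels for an arbitrary access structure, using syndromes of linear
codes and a split of the parties that is adapted to the coalition.

Several ingredients have earlier sources. The square-root saving
obtained from two halves of the input appears in~\cite{GKW} for
conditional disclosure, and in~\cite{Nir} for secret sharing. Detecting
the all-zero vector with two polynomials of square-root degree goes back
to~\cite{BBR}, and it underlies the matching vector protocols
of~\cite{DG,LVW1,LVW2}. Our variant, which uses rounding in place of a
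second prime, is in the spirit of the nonclassical polynomials
of~\cite{BL}. Pairs of keys with a common offset are familiar from
garbled circuits~\cite{KS}. Finally, blocks of prescribed weights,
hashing of inputs, and random coverings were used for secret sharing
in~\cite{LV}, \cite{ABNP}, and~\cite{AN}, respectively. The new elements
are the aligned reuse of keys in Theorem~\ref{thm:align} and the
labeling that leads to Theorem~\ref{thm:main}.

Section II fixes the model and the notation. Section III presents the
alignment scheme, and Section IV applies it to general access
structures. Section V summarizes the results and states what remains
open. The auxiliary lemmas are proved in the appendices.

\section{System Model}

\subsection{Secret Sharing for a General Access Structure}

The parties are the elements of $[n]$, and a coalition is a subset of
$[n]$.\footnote{We write $[n]=\{1,\cdots,n\}$ and identify sets with
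their binary indicator vectors. Logarithms are to base $2$, $H_2(\cdot)$
is the binary entropy function, and ${\bf 1}\{\cdot\}$ is the indicator
of a statement. An empty product equals $1$. All constants hidden in
$O(\cdot)$ are absolute.} An access structure is a monotone function
$f:2^{[n]}\to\{0,1\}$ with $f(\emptyset)=0$ and $f([n])=1$. The
coalitions with $f=1$ are authorized and the others are unauthorized.

Let $\Uc\subseteq f^{-1}(1)$ and $\Vc\subseteq f^{-1}(0)$ be non-empty.
A scheme for $(\Uc,\Vc)$ is a randomized map from a secret
$s\in\{0,1\}$ to $n$ shares, with the following two properties:

$1$) Every $x\in\Uc$ recovers $s$ from its shares with probability one.

$2$) For every $y\in\Vc$, the joint distribution of the shares of $y$ is
the same for $s=0$ and $s=1$.

We denote by $\sigma(\Uc,\Vc)$ the minimum, over all such schemes, of
the length in bits of the longest share. The quantity of interest is
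$\sigma(f)\triangleq\sigma(f^{-1}(1),f^{-1}(0))$.

Our schemes are described by a list of values, each of which is {\em
released} under a monotone condition on the coalition. As recalled in
Lemma~\ref{lem:basic}, releasing a value makes it available to the
non-empty coalitions that satisfy the condition and to no others. This
is inexpensive when the condition involves only a few parties.

\subsection{Blocks and Separating Labels}

Partition $[n]$ into blocks $B_1,\cdots,B_k$ of size at most $m$, where
empty blocks are allowed. For a coalition $S$, write $S_j=S\cap B_j$,
and let
$$\Xc_j=\{x_j:x\in\Uc\},\qquad \Yc_j=\{y_j:y\in\Vc\}.$$
Divide $[k]$ into a set $\Pc$ of {\em key blocks} and a set $\Qc$ of
{\em check blocks}. We put $\Zc_j=\Yc_j$ for $j\in\Pc$ and
$\Zc_j=\Xc_j$ for $j\in\Qc$. A labeling consists of maps
$\lambda_j:\Zc_j\to\Lambda_j$ into finite sets. We call it {\em
separating} if the following hold:

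$1$) For $j\in\Pc$, two distinct members of $\Yc_j$ that contain a
common member of $\Xc_j$ have distinct labels.

$2$) For $j\in\Qc$, two distinct members of $\Xc_j$ that are contained
in a common member of $\Yc_j$ have distinct labels.

A {\em key label} is a tuple $h\in\prod_{j\in\Pc}\Lambda_j$, and a {\em
check label} is a tuple $g\in\prod_{j\in\Qc}\Lambda_j$. Their numbers
are
$$\ell=\prod_{j\in\Pc}|\Lambda_j|\qquad\text{and}\qquad
r=\prod_{j\in\Qc}|\Lambda_j|.$$
Let $\Zc$ be the family of all coalitions $z$ with $z_j\in\Zc_j$ for
every $j$. For $z\in\Zc$, we write $h(z)=(\lambda_j(z_j))_{j\in\Pc}$ and
$g(z)=(\lambda_j(z_j))_{j\in\Qc}$. The same formulas define $h(y)$ for
$y\in\Vc$ and $g(x)$ for $x\in\Uc$.

\section{Secret Sharing with Separating Labels}

We begin with a linear scheme that explains where the interference
comes from. It has shares of $O(2^{n/2})$ bits, as in~\cite{Nir}, and no
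novelty is claimed for it. Split the parties into halves $P$ and $Q$.
For each $u\subseteq P$, draw a key bit $R_u$ and release it to the
coalitions $S$ with $S\cap P\not\subseteq u$. For each $v\subseteq Q$,
release the check
$$s+\sum_{u:\,f(u\cup v)=0}R_u \pmod 2$$
to the coalitions that contain $v$. An authorized $x$ knows every key
in the check with $v=x\cap Q$. An unauthorized $y$ misses the key
$R_{y\cap P}$, which occurs in every check that it sees. Hence,
flipping this key together with $s$ is invisible to $y$.

To shorten the shares, we would like all sets $u$ with the same label
to derive their bits from one short key, and all sets $v$ with the same
label to use one short collection of checks. But then the change of key
that flips the desired bit also flips many other bits. The scheme below
counts the blocks in which a term differs from the desired one. A term
whose count is a positive multiple of an integer $d\approx\sqrt k$ is not
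flipped at all. A term whose count is not a multiple of $d$ may be
flipped, but its effect is {\em aligned} with the noise. Both
properties can be arranged by looking at fewer than $d$ blocks at a
time, which gives the following result.

\begin{theorem}\label{thm:align}
If $(\Uc,\Vc)$ has a separating labeling on $k$ blocks of size at most
$m$, with $\ell$ key labels and $r$ check labels, then
$$\sigma(\Uc,\Vc)\leq(\ell+r)\,2^{O\left(\sqrt k\,(m+\log k)\right)}.$$
\end{theorem}

\begin{IEEEproof}
Let $d$ be the least power of two with $d^2>k$, so that
$2\leq d\leq2\sqrt k$. Let $\Tc$ be the family of subsets of $[k]$ with
fewer than $d$ elements, including the empty set. For $e\in\{0,1\}^k$,
write $|e|$ for its weight and $e_T=\prod_{j\in T}e_j$. By
Lemma~\ref{lem:poly}, there are integers $\gamma_0,\cdots,\gamma_{d-1}$
and $1\leq M\leq d^{2d-2}$ such that, for all $e\in\{0,1\}^k$,
\begin{align}
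\sum_{T\in\Tc}e_T&\equiv{\bf 1}\{d\text{ divides }|e|\}\pmod 2,
\label{eq:parity}\\
\sum_{T\in\Tc}\gamma_{|T|}\,e_T&=
\begin{cases}
M,&|e|=0,\\
0,&|e|\text{ is a positive multiple of }d.
\end{cases}\label{eq:integer}
\end{align}
Nothing is required of the second sum at the other weights.

For $x_j\in\Xc_j$, $y_j\in\Yc_j$, and $z_j\in\Zc_j$, define the mismatch
bits
$$\alpha_j(x,z)=
\begin{cases}
{\bf 1}\{x_j\not\subseteq z_j\},&j\in\Pc,\\
{\bf 1}\{x_j\neq z_j\},&j\in\Qc,
\end{cases}
\qquad
\beta_j(y,z)=
\begin{cases}
{\bf 1}\{z_j\neq y_j\},&j\in\Pc,\\
{\bf 1}\{z_j\not\subseteq y_j\},&j\in\Qc.
\end{cases}$$
We write $\alpha(x,z)$ and $\beta(y,z)$ for the vectors of these bits,
and $\alpha_T$ and $\beta_T$ for their products over $j\in T$. These
products depend only on the tuples $x_T$, $y_T$, and $z_T$ of the blocks
in $T$. Such tuples range over $\Xc_T=\prod_{j\in T}\Xc_j$ and the
similarly defined sets $\Yc_T$ and $\Zc_T$.

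{\em Keys:} For every key label $h$, the dealer draws an offset $D_h$,
and keys $K_{h,T,z_T}$ for all $T\in\Tc$ and $z_T\in\Zc_T$. All of these
are independent and uniform on $\mathbb{Z}_{2M}$. For each
$b\in\{0,1\}$, the value
\begin{equation}\label{eq:keyvalue}
K_{h,T,z_T}-b\,D_h
\end{equation}
is released to the coalitions $S$ with the following property:
\begin{equation}\label{eq:keyrule}
\begin{array}{c}
\beta_T(y,z)=b\text{ for every }y_T\in\Yc_T\text{ such that}\\
S_j\subseteq y_j\text{ for all }j\in T,\text{ and }
\lambda_j(y_j)=h_j\text{ for all }j\in T\cap\Pc.
\end{array}
\end{equation}
Enlarging $S$ leaves fewer tuples $y_T$ to be tested, so this condition
is monotone. For $z\in\Zc$, the dealer computes
\begin{equation}\label{eq:round}
\theta_z=\sum_{T\in\Tc}\gamma_{|T|}K_{h(z),T,z_T}\bmod 2M,
\qquad R_z={\bf 1}\{\theta_z\geq M\},
\end{equation}
where $\theta_z\in\{0,\cdots,2M-1\}$. Note that adding $M$ to $\theta_z$
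modulo $2M$ always flips $R_z$.

{\em Checks:} From here on, sums involving the bits $R_z$ or the noise
are taken modulo $2$. For every check label $g$, let
$$\Zc^g=\{z\in\Zc:g(z)=g,\ f(z)=0\}.$$
The dealer draws noise bits $(N_{g,T})_{T\in\Tc}$ uniformly subject to
$\sum_TN_{g,T}=s$, independently for different $g$ and independently of
the keys. For every $T\in\Tc$ and every $x_T\in\Xc_T$ with
$\lambda_j(x_j)=g_j$ for all $j\in T\cap\Qc$, the bit
\begin{equation}\label{eq:check}
C_{g,T,x_T}=N_{g,T}+\sum_{z\in\Zc^g}\alpha_T(x,z)R_z
\end{equation}
is released to the coalitions that contain $\bigcup_{j\in T}x_j$. This
completes the description of the scheme.

{\em Decodability:} Fix $x\in\Uc$ and let $g=g(x)$. The coalition $x$
receives $C_{g,T,x_T}$ for every $T\in\Tc$. By~\eqref{eq:parity},
\begin{equation}\label{eq:decode}
\sum_{T\in\Tc}C_{g,T,x_T}
=s+\sum_{z\in\Zc^g}{\bf 1}\{d\text{ divides }|\alpha(x,z)|\}\,R_z.
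\end{equation}
Consider a $z\in\Zc^g$ for which $d$ divides $|\alpha(x,z)|$. If
$\alpha(x,z)$ were zero, we would have $x\subseteq z$, contradicting
$f(x)=1$ and $f(z)=0$. Hence, $|\alpha(x,z)|$ is a positive multiple of
$d$.

Let $h=h(z)$ and $T\in\Tc$. Any tuple $y_T$ tested
in~\eqref{eq:keyrule} with $S=x$ has $x_j\subseteq y_j$ on $T$ and
$\lambda_j(y_j)=\lambda_j(z_j)$ on $T\cap\Pc$. We also have
$\lambda_j(x_j)=\lambda_j(z_j)$ on $\Qc$. Lemma~\ref{lem:agree} then
gives $\beta_T(y,z)=\alpha_T(x,z)$. Therefore, $x$
satisfies~\eqref{eq:keyrule} with $b=\alpha_T(x,z)$, possibly vacuously,
and it can compute
$$\sum_{T\in\Tc}\gamma_{|T|}\big(K_{h,T,z_T}-\alpha_T(x,z)D_h\big)
\equiv\theta_z\pmod{2M},$$
where the offset cancels by~\eqref{eq:integer}. Thus, $x$ knows every
$R_z$ that survives in~\eqref{eq:decode}, and it recovers $s$.

{\em Secrecy:} Fix $y\in\Vc$. Given $s$, the offsets, keys, and noise
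bits are uniformly distributed on a finite set $\Omega_s$. By
Lemma~\ref{lem:basic}, it suffices to exhibit a bijection from
$\Omega_0$ to $\Omega_1$ that preserves every value released to $y$.

We first shift the variables that carry the label $h^*=h(y)$:
\begin{equation}\label{eq:shift}
D_{h^*}\mapsto D_{h^*}+1,\qquad
K_{h^*,T,z_T}\mapsto K_{h^*,T,z_T}+\beta_T(y,z).
\end{equation}
All other offsets and keys are left unchanged. Suppose that a
value~\eqref{eq:keyvalue} with $h=h^*$ is released to $y$. The blocks of
$y$ itself form one of the tuples tested in~\eqref{eq:keyrule}, so
$b=\beta_T(y,z)$ and the value is preserved.

Let $\delta_z\in\{0,1\}$ indicate whether~\eqref{eq:shift} flips $R_z$.
This is a function of the keys, and $\delta_z=0$ unless $h(z)=h^*$. When
$h(z)=h^*$, the residue $\theta_z$ is shifted by
$\sum_T\gamma_{|T|}\beta_T(y,z)$. Moreover, $\beta(y,z)=0$ implies
$h(z)=h^*$. Hence, \eqref{eq:integer} shows that for every $z\in\Zc$,
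\begin{equation}\label{eq:delta}
d\text{ divides }|\beta(y,z)|\quad\Longrightarrow\quad
\delta_z={\bf 1}\{\beta(y,z)=0\}.
\end{equation}

Now consider a check $C_{g,T,x_T}$ that is released to $y$, so that
$x_j\subseteq y_j$ for $j\in T$. Any $z\in\Zc^g$ with $\delta_z=1$ has
the labels of $y$ on $\Pc$ and the labels of $x_T$ on $T\cap\Qc$.
Lemma~\ref{lem:agree} gives $\alpha_T(x,z)=\beta_T(y,z)$ for every such
$z$. The sum in~\eqref{eq:check} therefore changes by
\begin{equation}\label{eq:aligned}
I_{g,T}\triangleq\sum_{z\in\Zc^g}\beta_T(y,z)\,\delta_z.
\end{equation}
This is the alignment property: {\em the interference does not depend
on $x_T$}, so the single bit $N_{g,T}$ can absorb it in all these checks
at once.

We define $I_{g,T}$ by~\eqref{eq:aligned} for all $g$ and $T$. By
\eqref{eq:parity} and~\eqref{eq:delta},
\begin{equation}\label{eq:total}
\sum_{T\in\Tc}I_{g,T}\equiv
\big|\{z\in\Zc^g:\beta(y,z)=0\}\big|\pmod 2.
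\end{equation}
The condition $\beta(y,z)=0$ means that $z_j=y_j$ on $\Pc$ and
$z_j\subseteq y_j$ on $\Qc$. It implies $z\subseteq y$, so the
requirement $f(z)=0$ holds automatically. There are two cases for $g$.

$1$) For every $j\in\Qc$, the set $y_j$ contains a member of $\Xc_j$
with label $g_j$. This member is unique because the labeling is
separating, so the count in~\eqref{eq:total} is one. We add $I_{g,T}$ to
$N_{g,T}$ for every $T$.

$2$) For some $j\in\Qc$, there is no such member. Then the count
in~\eqref{eq:total} is zero. Fix the first such $j$. We have
$\{j\}\in\Tc$, and no check with the indices $g$ and $T=\{j\}$ is
released to $y$. We add $I_{g,T}$ to $N_{g,T}$ for every $T$, and then
flip $N_{g,\{j\}}$.

In both cases, $\sum_TN_{g,T}$ is flipped and all checks released to
$y$ are preserved. The resulting map translates the offsets and keys by
a fixed vector, and translates the noise by a vector that depends only
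on the keys. It is therefore a bijection from $\Omega_0$ to $\Omega_1$,
and the secrecy is perfect.

{\em Share size:} We have $|\Tc|\leq(k+1)^d$, and the blocks in any
$T\in\Tc$ contain at most $dm$ parties. Hence, there are at most
$2\ell(k+1)^d2^{dm}$ values~\eqref{eq:keyvalue}, each of at most
$2d\log d$ bits, and at most $r(k+1)^d2^{dm}$ checks. Each release
condition involves at most $dm$ parties, so Lemma~\ref{lem:basic} yields
$$\sigma(\Uc,\Vc)\leq(\ell+r)\cdot4d\log d\cdot(k+1)^d\,4^{dm}.$$
The claim follows from $d\leq2\sqrt k$.
\end{IEEEproof}

\section{Secret Sharing for General Access Structures}

It remains to find separating labelings with few labels. The identity
map is always separating, and it is economical when the sets to be
labeled are very sparse or very dense. A second choice is a syndrome.
If the columns of a binary matrix $\Hm$ outside $x_j$ are linearly
independent, then $\Hm y_j$ distinguishes all supersets $y_j$ of $x_j$.
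This takes about $|B_j\setminus x_j|$ bits.

As an informal illustration, suppose that the sets in $\Uc$ occupy one
third of each block and those in $\Vc$ occupy two thirds. A syndrome
then costs $2/3$ of a bit per party, in a key block as well as in a
check block. With half of the blocks of each kind,
$\ell\approx r\approx2^{n/3}$. When the sets in $\Uc$ are sparser, the
syndromes become longer. We then let $x$ select, from a short list, a
part of the block on which it has density $1/3$. Syndromes are used on
that part, and the sparse remainder of $x$ is labeled by itself. The
share size is multiplied by the length of the list, but the saving in
labels outweighs this cost. Applying this to all weights gives the main
result.

\begin{theorem}\label{thm:main}
Every access structure $f$ on $n\geq2$ parties has a perfect secret
sharing scheme for a one-bit secret with
$$\sigma(f)\leq\left(\frac{1+2\sqrt2}{3}\right)^{n}
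2^{O(n^{2/3}\log n)}.$$
\end{theorem}

\begin{IEEEproof}
Let $m=\lceil n^{1/3}\rceil$, and partition $[n]$ into
$k_0=\lceil n/m\rceil$ non-empty groups $G_1,\cdots,G_{k_0}$ of size at
most $m$. Classify the authorized coalitions by the numbers
$|x\cap G_i|$, and the unauthorized ones by the numbers
$|G_i\setminus y|$. There are at most
$(m+1)^{2k_0}=2^{O(n^{2/3}\log n)}$ pairs of classes. By
Lemma~\ref{lem:basic}, it suffices to prove the stated bound for one
pair $(\Uc,\Vc)$ of non-empty classes. Thus, assume that
$$|x\cap G_i|=w_i\quad\text{and}\quad|G_i\setminus y|=w_i'$$
for all $x\in\Uc$, $y\in\Vc$, and $i\in[k_0]$.

We apply Lemma~\ref{lem:cover} to each group $G_i$, either with the
weight $w_i$ or with the weight $w_i'$. We set $\epsilon_i=1$ in the
first case and $\epsilon_i=-1$ in the second. Let $\Fc_i$, $t_i$, $A_i$,
and $E_i$ be the family and the numbers that the lemma provides. The
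choices are made in order, with $\epsilon_i=1$ exactly when
$\sum_{i'<i}\epsilon_{i'}t_{i'}\leq0$. Since $0\leq t_i\leq m$ under
either choice, this ensures
\begin{equation}\label{eq:balance}
\Big|\sum_{i=1}^{k_0}\epsilon_it_i\Big|\leq m.
\end{equation}

If $\epsilon_i=1$, assign to each $x\in\Uc$ a pair in $\Fc_i$ that
serves $x\cap G_i$. If $\epsilon_i=-1$, assign to each $y\in\Vc$ a pair
in $\Fc_i$ that serves $G_i\setminus y$. These assignments partition
$\Uc$ and $\Vc$ into subclasses, and the number of pairs $(\Uc',\Vc')$
of non-empty subclasses is at most $\prod_i|\Fc_i|$. Fix one such pair.
It determines a member $(P_i,\Hm_i)$ of every $\Fc_i$. We label the
$2k_0$ blocks $P_i$ and $G_i\setminus P_i$ as follows.

$1$) If $\epsilon_i=1$, then $P_i$ is a key block, labeled by the
syndrome under $\Hm_i$. For $x\in\Uc'$, two supersets of $x\cap P_i$ in
$P_i$ can differ only on $P_i\setminus x$, where the columns of $\Hm_i$
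are independent. Hence, these $A_i$ labels are separating. The block
$G_i\setminus P_i$ is a check block, labeled by the identity map. This
takes at most $E_i$ labels.

$2$) If $\epsilon_i=-1$, then $P_i$ is a check block, labeled by the
syndrome under $\Hm_i$. For $y\in\Vc'$, the columns of $\Hm_i$ on
$P_i\setminus(G_i\setminus y)=P_i\cap y$ are independent. Distinct
subsets of $P_i\cap y$ therefore have distinct syndromes, and these
$A_i$ labels are separating. The block $G_i\setminus P_i$ is a key
block, labeled by the identity map. By passing to complements within
the block, we see that this takes at most $E_i$ labels.

The numbers of key labels and check labels thus satisfy
$$\ell\leq\prod_{\epsilon_i=1}A_i\prod_{\epsilon_i=-1}E_i,\qquad
r\leq\prod_{\epsilon_i=1}E_i\prod_{\epsilon_i=-1}A_i.$$
Summing the bounds~\eqref{eq:cover} of Lemma~\ref{lem:cover} over the
groups, we obtain
\begin{align*}
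\log\Big(\ell\prod_i|\Fc_i|\Big)&\leq
cn+\sum_i\epsilon_it_i+O(k_0\log m),\\
\log\Big(r\prod_i|\Fc_i|\Big)&\leq
cn-\sum_i\epsilon_it_i+O(k_0\log m).
\end{align*}
By~\eqref{eq:balance}, both right-hand sides are
$cn+O(n^{2/3}\log n)$. We now apply Theorem~\ref{thm:align} to each
pair $(\Uc',\Vc')$. With $k=2k_0$, its overhead is $2^{O(n^{2/3})}$.
Adding the share sizes over the pairs by Lemma~\ref{lem:basic} gives
$\sigma(\Uc,\Vc)\leq2^{cn+O(n^{2/3}\log n)}$, as required.
\end{IEEEproof}

We note that Theorem~\ref{thm:main} bounds the actual length of the
shares for a single bit. Sharing bits independently gives the same bound
per bit for secrets of every length. Also, the only non-linear step of
the dealer is the rounding in~\eqref{eq:round}. Some non-linearity is
unavoidable, since almost all access structures require shares of
$2^{n/2-o(n)}$ bits in linear schemes over a fixed finite field
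(see~\cite{Nir}). The worst-case share size of general schemes is
therefore smaller than that of linear schemes by a factor of at least
$2^{0.148n}$ for large $n$.

\section{Conclusions}

We have shown that every access structure on $n$ parties can be realized
for a one-bit secret with shares of $2^{0.3518n+o(n)}$ bits, lowering
the published exponent of $0.496$. The gain comes from reusing keys and
aligning the resulting interference at every unauthorized coalition.
The result is an upper bound only. We do not claim that the exponent is
optimal, and it remains open whether shares of $2^{o(n)}$ bits always
suffice.

\appendices

\section{Lemma~\ref{lem:basic}}

The following facts are standard~\cite{Ito,Benaloh}.

\begin{lemma}\label{lem:basic}
a) Consider a list of values in finite abelian groups, each with a
monotone condition that depends on at most $\nu$ parties. The values can
be shared, with at most $2^\nu$ group elements per party for each value,
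so that every non-empty coalition recovers the values whose conditions
it satisfies. Given the whole list, the distribution of the shares of
any coalition depends only on the values whose conditions it satisfies.

b) We have
$\sigma(\Uc_1\cup\Uc_2,\Vc)\leq\sigma(\Uc_1,\Vc)+\sigma(\Uc_2,\Vc)$ and
$\sigma(\Uc,\Vc_1\cup\Vc_2)\leq\sigma(\Uc,\Vc_1)+\sigma(\Uc,\Vc_2)$.
\end{lemma}

\begin{IEEEproof}
a) If the empty coalition satisfies a condition, give the value to every
party. Otherwise, for each of the at most $2^\nu$ minimal coalitions
that satisfy it, split the value into uniformly random summands, one
for each member. All splittings are independent. A coalition that fails
the condition misses a summand of each splitting of that value, so the
summands that it holds are independent and uniform.

b) For the first inequality, share $s$ independently under both
schemes. For the second, write $s=s_1+s_2$ modulo $2$ with $s_1$
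uniform, and share $s_i$ under the scheme for $(\Uc,\Vc_i)$. For
$y\in\Vc_1$, the shares from the first scheme are independent of
$(s_1,s_2)$ and of the other shares. Those from the second scheme depend
only on $s_2$, which is uniform for either secret. The case $y\in\Vc_2$
is symmetric.
\end{IEEEproof}

\section{Lemma~\ref{lem:poly}}

\begin{lemma}\label{lem:poly}
Let $d\geq2$ be a power of two with $d^2>k$. Then \eqref{eq:parity}
holds, and there are integers $\gamma_0,\cdots,\gamma_{d-1}$ for which
\eqref{eq:integer} holds with $M=d^{d-1}(d-1)!$.
\end{lemma}

\begin{IEEEproof}
If $|e|=w$, then $\sum_{|T|=i}e_T=\binom wi$. Let $w'$ be the remainder
of $w$ modulo $d$. Over the binary field, $(1+X)^d=1+X^d$, so $(1+X)^w$
and $(1+X)^{w'}$ agree modulo $X^d$. Hence,
$$\sum_{i<d}\binom wi\equiv\sum_{i<d}\binom{w'}i=2^{w'}\pmod2,$$
which is odd exactly when $w'=0$. This proves~\eqref{eq:parity}.

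Next, let $p(w)=\prod_{i=1}^{d-1}(id-w)$. We have $p(0)=M$. Since
$k<d^2$, the polynomial $p$ vanishes at every positive multiple of $d$
that is at most $k$. By Newton's formula,
$p(w)=\sum_{i<d}\gamma_i\binom wi$, where $\gamma_i$ is the $i^{th}$
forward difference of $p$ at $0$, which is an integer. This
proves~\eqref{eq:integer}.
\end{IEEEproof}

\section{Lemma~\ref{lem:agree}}

\begin{lemma}\label{lem:agree}
Consider a separating labeling, and let $x_j\in\Xc_j$, $y_j\in\Yc_j$,
and $z_j\in\Zc_j$, with $x_j\subseteq y_j$. Assume that
$\lambda_j(z_j)=\lambda_j(y_j)$ if $j\in\Pc$, and that
$\lambda_j(z_j)=\lambda_j(x_j)$ if $j\in\Qc$. Then
$\alpha_j(x,z)=\beta_j(y,z)$.
\end{lemma}

\begin{IEEEproof}
Let $j\in\Pc$. If $z_j=y_j$, then $x_j\subseteq z_j$. Conversely, if
$x_j\subseteq z_j$, then $z_j$ and $y_j$ are members of $\Yc_j$ that
contain $x_j$ and have the same label, so they are equal.

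Let $j\in\Qc$. If $z_j=x_j$, then $z_j\subseteq y_j$. Conversely, if
$z_j\subseteq y_j$, then $z_j$ and $x_j$ are members of $\Xc_j$ that lie
in $y_j$ and have the same label, so they are equal.
\end{IEEEproof}

\section{Lemma~\ref{lem:entropy}}

For $u,v\geq0$, let $J(u,v)=(u+v)H_2\left(\frac u{u+v}\right)$, with
$J(0,0)=0$. This function is concave and homogeneous of degree one.

\begin{lemma}\label{lem:entropy}
For $0\leq a<1/3$, define
\begin{align*}
\pi&=\max\Big\{\frac{9a}4,\frac{9a-1}2\Big\},&
F&=J\Big(a-\frac\pi3,\,1-a-\frac{2\pi}3\Big),\\
\psi&=H_2(a)-\pi H_2(1/3),&
\phi&=\psi-F+\frac{2\pi}3.
\end{align*}
Then both arguments of $J$ are non-negative, $0\leq\psi\leq c$, and
$\phi+\psi\leq2c$, where $c$ is given by~\eqref{eq:c}.
\end{lemma}

\begin{IEEEproof}
We have $\pi\leq3a<1$, so both arguments are non-negative. Concavity
gives $H_2(a)\geq3aH_2(1/3)$, and hence $\psi\geq0$. We will use
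$$H_2(1/3)=\log3-\tfrac23,\qquad H_2(1/9)=2\log3-\tfrac83,$$
the bound $\log3>19/12$, which follows from $3^{12}>2^{19}$, and the
elementary inequality
\begin{equation}\label{eq:legendre}
H_2(a)-\tau a\leq\log(1+2^{-\tau}),
\end{equation}
which holds for all real $\tau$. Since $\pi\geq9a/4$ and
$H_2(1/3)>8/9$,
$$\psi\leq H_2(a)-2a\leq\log(5/4)<c.$$

Suppose that $a\geq2/9$. Then $\pi=(9a-1)/2$ and $a-\pi/3=(1-\pi)/9$, so
$F=(1-\pi)H_2(1/9)$. Substituting and using~\eqref{eq:legendre}, we get
\begin{align*}
\phi+\psi&=2H_2(a)-2\log3+\frac83-\frac{2\pi}3\\
&=2\Big(H_2(a)-\frac32a+\frac32-\log3\Big)\\
&\leq2\Big(\log(1+2^{-3/2})+\frac32-\log3\Big)=2c.
\end{align*}

Suppose instead that $a\leq2/9$. Then $\pi=9a/4$ and
$F=J(a/4,1-5a/2)$. This is a concave function of $a$, equal to $0$ at
$a=0$ and to $\frac12H_2(1/9)$ at $a=2/9$. Hence, $F\geq\pi H_2(1/9)$,
and
\begin{align*}
\phi+\psi&\leq2H_2(a)-\frac{9a}4\Big(4\log3-\frac{14}3\Big)\\
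&\leq2\Big(H_2(a)-\frac{15}8a\Big)\leq2\log(1+2^{-15/8})<2c.
\end{align*}
The last step holds because $1+2^{-15/8}<1.273$, while $2^c>1.276$.
\end{IEEEproof}

\section{Lemma~\ref{lem:cover}}

Let $G$ be a set of size $\mu$, and fix integers $w$, $p$, and $u$. We
consider pairs $(P,\Hm)$, where $P\subseteq G$ has size $p$, and $\Hm$
is a binary matrix with $p-u+1$ rows whose columns are indexed by $P$.
Such a pair {\em serves} a $w$-element set $S\subseteq G$ if
$|S\cap P|=u$ and the columns indexed by $P\setminus S$ are linearly
independent over the binary field. We write
$$A=2^{p-u+1}\qquad\text{and}\qquad E=\binom{\mu-p}{w-u}.$$
Thus, a syndrome takes one of $A$ values, and $S\setminus P$ takes at
most $E$ values as $S$ ranges over the sets served by a given pair.

\begin{lemma}\label{lem:cover}
Let $m\geq2$, $1\leq\mu\leq m$, and $0\leq w\leq\mu$. There are integers
$p$ and $u$, a real number $t\in[0,m]$, and a family $\Fc$ of pairs,
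such that every $w$-element subset of $G$ is served by some member of
$\Fc$, and
\begin{equation}\label{eq:cover}
\begin{aligned}
\log(|\Fc|A)&\leq c\mu+t+O(\log m),\\
\log(|\Fc|E)&\leq c\mu-t+O(\log m).
\end{aligned}
\end{equation}
\end{lemma}

\begin{IEEEproof}
First, let $0\leq u\leq w$ and $0\leq p-u\leq\mu-w$ be arbitrary, and
draw $P$ and $\Hm$ uniformly. For a fixed $S$, the event $|S\cap P|=u$
has probability
$$q=\binom pu\binom{\mu-p}{w-u}\Big/\binom\mu w.$$
Given this event, each of the $2^{p-u}-1$ non-trivial combinations of
the relevant columns vanishes with probability $2^{-(p-u+1)}$. The pair
therefore serves $S$ with probability at least $q/2$. Among
$\lceil2\mu/q\rceil$ independent pairs, none serves $S$ with probability
at most $\exp(-\mu)$. Since $2^\mu\exp(-\mu)<1$, there is a family that
serves every $S$ and has
\begin{equation}\label{eq:family}
\log|\Fc|\leq\log\binom\mu w-\log\binom pu-\log E+O(\log m).
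\end{equation}

Now let $a=w/\mu$. If $a\geq1/3$, choose $p=\mu$, $u=w$, and $t=c\mu$.
Then $E=1$, $\log|\Fc|=O(\log m)$, and
$\log A\leq2\mu/3+1\leq2c\mu+1$, which gives~\eqref{eq:cover}.

If $a<1/3$, take $\pi$, $F$, $\psi$, and $\phi$ from
Lemma~\ref{lem:entropy}, and choose
$$u=\lfloor\pi\mu/3\rfloor,\qquad p=3u,\qquad t=(c-\psi)\mu.$$
That lemma shows that $u\leq w$, $p-u\leq\mu-w$, and $0\leq t\leq m$. For
integers $i,j\geq0$ with $i+j\leq m$, we have
$\log\binom{i+j}i=J(i,j)+O(\log m)$. In this range, changing the
arguments of $J$ by a bounded amount changes its value by $O(\log m)$.
Hence, up to additive errors of $O(\log m)$,
$$\log\binom\mu w=\mu H_2(a),\quad
\log\binom pu=\mu\pi H_2(1/3),\quad
\log E=\mu F,\quad
\log A=\frac{2\pi\mu}3.$$
Substituting in~\eqref{eq:family} yields
$$\log(|\Fc|E)\leq\psi\mu+O(\log m),\qquad
\log(|\Fc|A)\leq\phi\mu+O(\log m).$$
Finally, $\psi\mu=c\mu-t$, and Lemma~\ref{lem:entropy} gives
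$\phi\mu\leq(2c-\psi)\mu=c\mu+t$.
\end{IEEEproof}

\end{document}
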